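\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\KL}{\mathrm{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\err}{err}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{ques}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
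\numberwithin{equation}{section}

\begin{document}

\title{Rigidity, Rank and Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 68Q17; Secondary 05C50, 05C48, 15A03.}

\begin{abstract}
Let $M$ be an $n\times n$ matrix. Its rigidity $\cR_M(r)$ is the least number of entries that must be changed to bring its rank down to $r$. Explicit matrices with $\cR_M(r)=\Omega(\frac{n^2}{r}\log\frac nr)$ have been known since the 1990s, and it is a long-standing problem to do better.

We improve this bound in characteristic zero. For $(\log n)^{40}\le r\le n^{1/(\log\log n)^2}$ we give an explicit matrix, with integer entries of $O(\log n)$ bits, whose rigidity over $\C$ is $\Omega\bigl(\frac{n^2}{r}\cdot\frac{\log^2 n}{\log r\,(\log\log n)^2}\bigr)$. This follows from the sparse case of a conjecture of Lovett, which we prove up to logarithmic factors in the exponent: if a matrix of rank $r$ has a fraction $u/r$ of nonzero entries, where $\log r\le u\le r^{1/20}$, then it has an all-zero submatrix of relative size $\exp(-O(\sqrt{u\log r}\,\log u))$. The proof plays matrix scaling against expansion, as in the work of Tang, Zhang and Elphick on the inertia bound.
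\end{abstract}
\maketitle

\section{Introduction}
Matrix rigidity was introduced by Valiant~\cite{Valiant} as a way to prove lower bounds for linear circuits. Here is the definition.

Let $M$ be an $n\times n$ complex matrix. The \emph{rigidity} $\cR_M(r)$ is the least number of nonzero entries in a complex matrix $S$ such that $M-S$ has rank at most $r$. A family of integer matrices is \emph{explicit} if it can be written down deterministically in time polynomial in $n$. All logarithms are natural.

A generic matrix has rigidity $(n-r)^2$. Far less is known for explicit matrices. The classical bound, due to Friedman~\cite{Friedman} over finite fields and to Shokrollahi, Spielman and Stemann~\cite{SSS} in general, is
\begin{equation}\label{eq:classical}
\cR_M(r)=\Omega\Bigl(\frac{n^2}{r}\log\frac nr\Bigr)\qquad(\log^2n\le r\le n/2).
\end{equation}
Its proof shows that fewer changes leave some $(r+1)\times(r+1)$ submatrix untouched, and this combinatorial statement cannot be improved. Stronger bounds are known for matrices that are not explicit in the above sense: matrices of square roots of primes (see~\cite{Lokam}), random Toeplitz matrices~\cite{GT}, and matrices over finite fields constructed with an NP oracle~\cite{AC,BHPT}. Lokam's survey~\cite{Lokam} describes the history of the following question, which to our knowledge has remained open.

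\begin{ques}\label{ques:main}
Are there explicit matrices whose rigidity exceeds the bound~\eqref{eq:classical} by an unbounded factor?
\end{ques}

Our first theorem gives a positive answer over $\C$, and hence over $\mathbb R$ and $\mathbb Q$. Let $p$ be the least prime greater than $n$. For $r<n$, let $V$ be the $n\times(r+1)$ integer matrix in which $V_{ij}\in\{0,\dots,p-1\}$ is the residue of $i^{j-1}$ modulo $p$, and put $M_{n,r}=VV^\top$. The entries of $M_{n,r}$ are integers between $0$ and $4n^3$.

\begin{thm}\label{thm:rigid}
If $n$ is sufficiently large and $(\log n)^{40}\le r\le n^{1/(\log\log n)^2}$, then
\[
\cR_{M_{n,r}}(r)=\Omega\Bigl(\frac{n^2}{r}\cdot\frac{\log^2n}{\log r\,(\log\log n)^2}\Bigr).
\]
\end{thm}

Thus the gain over~\eqref{eq:classical} is unbounded as soon as $\log r=o(\log n/(\log\log n)^2)$. When $r$ is polylogarithmic in $n$, the gain is a factor $(\log n)^{1-o(1)}$.

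The route to Theorem~\ref{thm:rigid} was proposed by Lovett~\cite{Lovett} in his work on the log-rank conjecture. If $M$ itself has rank $O(r)$, then the matrix $S$ of changes has low rank as well as being sparse. Lovett conjectured that such matrices have much larger all-zero submatrices than sparsity alone guarantees. We say that a submatrix has \emph{size at least $s$} if it has at least $s$ rows and at least $s$ columns.

\begin{conj}[\cite{Lovett}]\label{conj:lovett}
Let $1\le u\le r/2$. Every real $n\times n$ matrix of rank $r$ with at most $un^2/r$ nonzero entries has an all-zero submatrix of size at least $n\exp(-O(\sqrt u))$.
\end{conj}

Lovett observed that this would replace $\log\frac nr$ by $\log^2\frac nr$ in~\eqref{eq:classical}. Singer and Sudan~\cite{SS} studied the conjecture in the language of point--hyperplane incidences. Hunter, Milojevi\'c, Sudakov and Tomon~\cite{HMST} proved its conclusion for nonnegative integer matrices whose average entry is at most $u/r$. For rigidity, however, no assumption can be made on the signs or the magnitudes of the entries. Our next theorem makes none.

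\begin{thm}\label{thm:zero}
There are absolute constants $C$ and $r_0$ with the following property. Let $r\ge r_0$ be an integer and let $\log r\le u\le r^{1/20}$. Every complex $n\times n$ matrix of rank at most $r$ with at most $un^2/r$ nonzero entries has an all-zero submatrix of size at least
\[
n\exp\bigl(-C\sqrt{u\log r}\,\log u\bigr).
\]
\end{thm}

For comparison we record two known facts. The first is the best earlier bound that we know of for unrestricted entries. The second is essentially Lovett's example, and it shows that the power $\sqrt u$ in Theorem~\ref{thm:zero} is optimal.

\begin{prop}\label{prop:known}
\leavevmode
\begin{enumerate}
\item If $1\le u\le r/100$, then every $n\times n$ matrix of rank at most $r$ with at most $un^2/r$ nonzero entries has an all-zero submatrix of size at least $\frac12e^{-9u}n$.
\item If $u\le r$ is a perfect square, then for some $n$ there is such a matrix with no all-zero submatrix of size greater than $2^{-\sqrt u}n$.
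\end{enumerate}
\end{prop}

Our method comes from the theorem of Tang, Zhang and Elphick~\cite{TZE} that a Hermitian matrix which vanishes on the diagonal and on the edges of an expander has many nonnegative eigenvalues. Following Kwan and Wigderson~\cite{KW}, they rescale the matrix, which changes neither its zero pattern nor its inertia. After rescaling, small inertia forces the top eigenvector to have small $\infty$-norm, and entrywise products of eigenvectors can then be tested against the expander. Chen and Zhang~\cite{CZ} recently sharpened their bound. Earlier uses of scaling in rank lower bounds include~\cite{Forster,BDWY}.

We apply this idea to rank. We rescale the rows so that \emph{every} unit vector in the column space has small $\infty$-norm, and we test the entrywise product $K\circ\overline K$, where $K$ is the projection onto that space, against the support of the matrix. Two further ingredients are needed. No expander is given to us, so we create one by minimizing an entropy potential. Moreover, the nonzero entries of a column may have very different magnitudes, and a norm only detects the largest of them. We reach the others through linear combinations of columns in which the large entries cancel. The resulting dichotomy is reminiscent of the protocol of Babai, Frankl and Simon~\cite{BFS} for disjointness under product distributions.

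\begin{remark}
We do not prove Conjecture~\ref{conj:lovett} in full. Theorem~\ref{thm:zero} loses a factor $\sqrt{\log r}\,\log u$ in the exponent, and it says nothing when a constant fraction of the entries are nonzero. Likewise, Theorem~\ref{thm:rigid} does not cover $r=n^{\Omega(1)}$, and it is far from the rigidity required for Valiant's circuit lower bounds.
\end{remark}

In Section~\ref{sec:expanders} we prove Theorems~\ref{thm:zero} and~\ref{thm:rigid}, assuming a statement about sparse vectors in rescaled subspaces. That statement is proved in Section~\ref{sec:flat}. Section~\ref{sec:conclusion} lists open problems, and Appendix~\ref{sec:known} contains the short proof of Proposition~\ref{prop:known}.

\section{Zero submatrices via expanders}\label{sec:expanders}
We start with the scaling step. Let $X$ be a finite set with positive weights $m(a)$, $a\in X$. We regard $m$ as a measure, write $\int_Sh(a)\,da=\sum_{a\in S}m(a)h(a)$, and give $\C^X$ the inner product $\langle f,g\rangle=\int_X f\overline g$ and the corresponding norm $\norm\cdot_2$.

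\begin{defn}
A subspace $\cV\subseteq\C^X$ is \emph{flat} if $\norm f_\infty\le\norm f_2$ for all $f\in\cV$.\end{defn}

The next lemma takes the place of the scaling lemma of~\cite{KW,TZE}. It is a form of the leverage score reweighting of Cohen, Lee, Musco, Musco, Peng and Sidford~\cite{CLMMPS}, and we include a proof.

\begin{lem}\label{lem:scale}
Let $\cW\subseteq\C^X$ be a subspace of dimension at most $r$. There is a function $\theta:X\to[0,\infty)$ with $m(\{\theta=0\})\le r$ such that $\{\theta f:f\in\cW\}$ is flat.
\end{lem}
\begin{proof}
Choose $x_a\in\C^r$ so that $\cW$ consists of the functions $a\mapsto x_a^*y$ with $y\in\C^r$. For $t>0$ and $s\in(0,1]^X$ put $G=tI+\sum_as_ax_ax_a^*$. The function
\[
s\longmapsto\log\det G-\sum_am(a)\log s_a
\]
tends to infinity when some $s_a$ tends to $0$, so it attains its minimum. At a minimizer we have $s_ax_a^*G^{-1}x_a\le m(a)$, with equality whenever $s_a<1$. The left-hand sides sum to at most $r$, so $m(\{s<1\})\le r$. The Cauchy--Schwarz inequality gives
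\[
s_a\abs{x_a^*y}^2\le m(a)\,y^*Gy=m(a)\Bigl(t\,y^*y+\sum_zs_z\abs{x_z^*y}^2\Bigr).
\]
Let $t\to0$ along a sequence for which the minimizers converge, and now write $s$ for the limit. Then $m(\{s=0\})\le r$ and the last inequality holds with $t=0$. Hence $\theta(a)=\sqrt{s_a/m(a)}$ has the required properties.
\end{proof}

Let $\cV$ be flat, with orthonormal basis $(e_i)$. Its \emph{kernel} is $K(a,z)=\sum_ie_i(a)\overline{e_i(z)}$. Since $K(a,a)$ is the maximum of $\abs{f(a)}^2$ over $f\in\cV$ with $\norm f_2\le1$, we have
\begin{equation}\label{eq:kernel}
f(a)=\int_XK(a,z)f(z)\,dz\quad(f\in\cV),\qquad\int_X\abs{K(a,z)}^2dz=K(a,a)\le1.
\end{equation}
Also $\abs{K(a,z)}=\abs{K(z,a)}\le1$ and $\int_XK(a,a)\,da=\dim\cV$. We view $\abs K^2=K\circ\overline K$ as a weighted graph on $X$, and for $S,E\subseteq X$ we write
\[
e(S,E)=\int_S\int_E\abs{K(a,z)}^2\,dz\,da.
\]
If the support of each column sends little weight into every small set, then many columns lie in one small subspace. This is the content of the following proposition, which is proved in Section~\ref{sec:flat}.

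\begin{prop}\label{prop:compress}
There are absolute constants $C_1$ and $w_0$ with the following property. Let $r\ge2$ and $w\ge w_0$ be integers, and let $k\ge1$ satisfy $k\log r\le w$. Suppose that $m(X)=2r$ and that $\cV\subseteq\C^X$ is flat of dimension at most $r$. Let $(f_b)_{b\in Y}$ be a finite nonempty family in $\cV$ whose supports $S_b$ satisfy
\begin{equation}\label{eq:hyp}
m(S_b)\le w,\qquad e(S_b,E)\le k\quad\text{whenever }m(E)\le w^{18}.
\end{equation}
Then there are fewer than $2w^2$ members of the family whose span contains $f_b$ for at least $\abs Y\exp(-C_1k\log r\log w)$ indices $b$.
\end{prop}

We write $\Ent$, $\Inf$ and $\KL$ for entropy, mutual information and relative entropy, and use their standard properties~\cite{CT}. For a probability distribution $\pi$ on a set of $N$ points, put $\df(\pi)=\log N-\Ent(\pi)\ge0$. If $\pi(S)>0$, then $\Ent(\pi)\le\log2+\pi(S)\log\abs S+(1-\pi(S))\log N$, and therefore
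\begin{equation}\label{eq:entropy}
\abs S\ge N\exp\Bigl(-\frac{\df(\pi)+\log2}{\pi(S)}\Bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $M$ be the given matrix, and set
\[
w=\lceil8u\rceil,\qquad k=2\sqrt{u/\log r},\qquad\kappa=1280\sqrt{\log r}\,\log w.
\]
Then $k\ge2$ and $k\log r\le w$. If $r_0$ is large enough, then $w$ is larger than any prescribed constant and $w^{19}\le r$.

For distributions $\mu$ on the rows and $\nu$ on the columns, let $\eps(\mu,\nu)$ be the probability that $M_{ab}\ne0$ when $a\sim\mu$ and $b\sim\nu$ are independent. Fix a pair $(\mu,\nu)$ that minimizes
\[
\df(\mu)+\df(\nu)+\kappa\sqrt{r\,\eps(\mu,\nu)},
\]
and write $\eps=\eps(\mu,\nu)$. Comparison with the uniform distributions gives
\begin{equation}\label{eq:min}
\df(\mu)\le\kappa\sqrt u,\qquad\df(\nu)\le\kappa\sqrt u,\qquad\eps\le u/r.
\end{equation}
Minimality makes the support of $M$ an expander in the following sense: unless the rows are reweighted heavily, few nonzero entries lie in columns of unusually large degree.

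\begin{claim}\label{claim:expand}
Let $\mu'$ be a random distribution on the rows with $\E\mu'=\mu$, and put $\deg'(b)=\mu'(\{a:M_{ab}\ne0\})$. Then
\[
r\,\E\sum_b\nu(b)\deg'(b)\,\one[\deg'(b)\ge4\eps]\le\frac{8\sqrt u}{\kappa}\bigl(\E\,\KL(\mu'\Vert\mu)+\log2\bigr).
\]
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:expand}]
If $\eps=0$, the left-hand side is zero, so assume that $\eps>0$. Given $\mu'$, split the columns into two parts according to whether $\deg'(b)\ge4\eps$. Select one part with probability equal to its $\nu$-measure, and let $\nu'$ be $\nu$ conditioned on that part. Put $\eps'=\eps(\mu',\nu')$. Then $\E\eps'=\eps$, and
\[
\E\df(\mu')=\df(\mu)+\E\,\KL(\mu'\Vert\mu),\qquad\E\df(\nu')\le\df(\nu)+\log2.
\]
By the minimality of $(\mu,\nu)$,
\[
\kappa\sqrt r\,\bigl(\sqrt\eps-\E\sqrt{\eps'}\bigr)\le\E\,\KL(\mu'\Vert\mu)+\log2.
\]
When the part with $\deg'(b)\ge4\eps$ is selected, we have $\eps'\ge4\eps$. Hence the left-hand side of the claim is at most
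\[
r\,\E\bigl[\eps'\,\one[\eps'\ge4\eps]\bigr]\le4r\,\E\bigl(\sqrt{\eps'}-\sqrt\eps\bigr)^2=8r\sqrt\eps\,\bigl(\sqrt\eps-\E\sqrt{\eps'}\bigr).
\]
The claim follows because $r\eps\le u$.
\end{proof}

Next we rescale. Let $X$ be the support of $\mu$ and let $m=2r\mu$. Apply Lemma~\ref{lem:scale} to the span of the columns of $M$, restricted to $X$. We obtain a function $\theta$ and a flat space $\cV$, with kernel $K$, that contains the rescaled columns $f_b(a)=\theta(a)M_{ab}$. Let $S_b$ be the support of $f_b$, and put
\[
\eta_b(z)=\int_{S_b}\abs{K(a,z)}^2\,da,\qquad k_b=\int_X\eta_b(z)\,\one[\eta_b(z)\ge w^{-18}]\,dz.
\]
We bound $k_b$ by testing $\abs K^2$ against Claim~\ref{claim:expand}.

Put $h(a)=1-K(a,a)\in[0,1]$. Its $\mu$-average is $\bar h=1-\dim\cV/(2r)\ge\frac12$. By~\eqref{eq:kernel}, the symmetric function
\[
P(a,z)=2r\abs{K(a,z)}^2+h(a)h(z)/\bar h
\]
satisfies $0\le P\le4r$ and $\sum_a\mu(a)P(a,z)=1$ for each $z$. Let $j=\lfloor r/w^{19}\rfloor\ge1$, draw $z_1,\dots,z_j$ independently from $\mu$, and define
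\[
\mu'(a)=\mu(a)\varphi(a),\qquad\varphi(a)=\frac1j\sum_{i=1}^jP(a,z_i).
\]
Then $\mu'$ is a probability distribution and $\E\mu'=\mu$. Since $\E\varphi(a)^2\le1+4r/j$, Jensen's inequality gives
\[
\E\,\KL(\mu'\Vert\mu)+\log2\le\log(1+8w^{19})+\log2\le20\log w.
\]
On the other hand, $\deg'(b)\ge\frac1j\sum_i\eta_b(z_i)$. If some $\eta_b(z_i)$ is at least $w^{-18}$, then $\deg'(b)\ge w/r\ge4\eps$. Therefore
\[
\E\bigl[\deg'(b)\,\one[\deg'(b)\ge4\eps]\bigr]\ge\E\,\frac1j\sum_{i=1}^j\eta_b(z_i)\,\one[\eta_b(z_i)\ge w^{-18}]=\frac{k_b}{2r},
\]
and Claim~\ref{claim:expand} yields
\[
\sum_b\nu(b)k_b\le\frac{320\sqrt u\log w}{\kappa}=\frac k8.
\]
We also have $\sum_b\nu(b)m(S_b)\le2r\eps\le w/4$. By Markov's inequality, the set $Y$ of columns with $k_b\le k/2$ and $m(S_b)\le w$ has $\nu(Y)\ge\frac12$. For $b\in Y$ and $m(E)\le w^{18}$,
\[
e(S_b,E)=\int_E\eta_b\le k_b+w^{-18}m(E)\le\frac k2+1\le k.
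\]

Thus Proposition~\ref{prop:compress} applies. It gives $Y_0,Y_1\subseteq Y$ with $\abs{Y_0}<2w^2$ such that $f_b\in\operatorname{span}\{f_{b'}:b'\in Y_0\}$ for all $b\in Y_1$. By~\eqref{eq:entropy} and~\eqref{eq:min}, the size of $Y_1$ satisfies
\[
\abs{Y_1}\ge n\exp\bigl(-2\kappa\sqrt u-2\log2-C_1k\log r\log w\bigr).
\]
Let $X_1$ be the set of $a\in X$ with $\theta(a)\ne0$ that lie in no $S_b$ with $b\in Y_0$. Then $M_{ab}=0$ for all $a\in X_1$ and $b\in Y_1$. Moreover $m(X_1)\ge2r-r-2w^3\ge r/2$, so $\mu(X_1)\ge\frac14$ and
\[
\abs{X_1}\ge n\exp\bigl(-4\kappa\sqrt u-4\log2\bigr).
\]
Both $\kappa\sqrt u$ and $k\log r\log w$ are $O(\sqrt{u\log r}\,\log u)$, which completes the proof.
\end{proof}

We deduce Theorem~\ref{thm:rigid} by Lovett's argument~\cite{Lovett}.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Any $r+1$ rows of $V$ form a Vandermonde matrix modulo $p$, so their determinant is a nonzero integer. Hence $M=M_{n,r}$ has rank $r+1$, and each of its $(r+1)\times(r+1)$ submatrices is nonsingular. Suppose that $M-S$ has rank at most $r$. Then $S$ has rank at most $3r$, and it has no all-zero submatrix of size $r+1$.

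Let $c>0$ be a small absolute constant, and put
\[
u=\frac{c\log^2n}{\log r\,(\log\log n)^2}.
\]
For large $n$, the assumptions on $r$ give $\log(3r)\le u\le\log^2n\le(3r)^{1/20}$. If $S$ had at most $un^2/(3r)$ nonzero entries, then Theorem~\ref{thm:zero} would give an all-zero submatrix of size at least
\[
n\exp\bigl(-C\sqrt{u\log(3r)}\,\log u\bigr)\ge n\exp\bigl(-2C\sqrt{2c}\,\log n\bigr)\ge\sqrt n\ge r+1,
\]
provided that $c$ is small enough. This contradiction shows that $\cR_M(r)>un^2/(3r)$.
\end{proof}

\section{Sparse vectors in flat subspaces}\label{sec:flat}
This section proves Proposition~\ref{prop:compress}. We refer to the elements of $X$ as rows.

The plan is to narrow down a random $b\in Y$ in rounds, while marking more and more rows. We keep a random sample of the marked rows, and we require all surviving supports $S_b$ to meet this sample in the same small set. If the surviving vectors still span a large space, then short linear combinations of them vanish on the whole sample. Such combinations have much of their norm on unmarked rows, and this tells us which rows to mark next. Each round uses up a constant amount of the budget $k$ in~\eqref{eq:hyp}, at a proportional cost in entropy.

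The sampling is in the spirit of spectral sparsification~\cite{SpSr}. We control it by the method of Ahlswede and Winter~\cite{AW}, using the Golden--Thompson inequality: $\tr e^{A+B}\le\tr(e^Ae^B)$ for Hermitian $A$ and $B$; see~\cite[Chapter~IX]{Bhatia}.

Fix the data of Proposition~\ref{prop:compress}, and set
\begin{gather*}
d=w^2,\qquad q=16d,\qquad\delta=\frac1{qw},\qquad\sigma=w^{-7},\\
\Lambda=16(\log(2r)+1),\qquad\lambda=\Lambda(10\log w+1)+512(\log(2r)+3).
\end{gather*}
Since $k\ge1$ and $k\log r\le w$, we have $\Lambda=O(w)$ and $\lambda k=O(k\log r\log w)=O(w\log w)$. We take $w_0$ large enough that
\begin{equation}\label{eq:large}
2\lambda k\le d,\qquad256\Lambda\le w^2,\qquad256(d+1)w^{15}\le w^{18}.
\end{equation}

\begin{defn}
A \emph{state} consists of a set $\Delta\subseteq X$ of \emph{marked} rows, a set $E_a\subseteq X$ and an integer $\xi_a\ge0$ for each $a\in\Delta$, a set $T\subseteq\Delta$, and a probability distribution $\pi$ on $Y$. For $a\in\Delta$ and $b\in Y$ we write
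\[
c(a)=\int_{E_a}\abs{K(a,z)}^2dz,\qquad\rho_a(b)=\int_{S_b\setminus E_a}\abs{K(a,z)}^2dz.
\]
We require that $\xi_a=0$ whenever $c(a)=0$, and that
\begin{equation}\label{eq:hits}
S_b\cap\{a\in\Delta:\xi_a>0\}=T\qquad\text{whenever }\pi(b)>0.
\end{equation}
The state has \emph{age $t$} if
\begin{equation}\label{eq:age}
m\Bigl(\bigcup_{a\in\Delta}E_a\Bigr)\le256\,tw^{15},\qquad\int_\Delta\rho_a(b)\,da\le t\sigma w\quad\text{for all }b\in Y.
\end{equation}
It is \emph{final} if the span of fewer than $2d$ members of the family contains $f_b$ with probability at least $\frac12$ when $b\sim\pi$.
\end{defn}

Consider a state. For $a\in\Delta$ and $f\in\cV$ put
\[
L_af=\int_{E_a}K(a,z)f(z)\,dz.
\]
By~\eqref{eq:kernel}, this is a truncated version of $f(a)$. Let $Q_a$ be the Hermitian operator on $\cV$ with $\langle Q_af,f\rangle=\abs{L_af}^2/c(a)$, where $Q_a=0$ if $c(a)=0$. The Cauchy--Schwarz inequality gives $0\preceq Q_a\preceq I$. Put $p_a=\Lambda c(a)m(a)$, and define
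\[
A=\sum_{a\in\Delta}\Bigl(\frac{p_a}2-\xi_a\Bigr)Q_a,\qquad\gain(b)=\int_{S_b\cap\Delta}c(a)\,da,\qquad\err(b)=\sum_{a:\,\xi_a>0}\frac{\xi_a\rho_a(b)}{c(a)}.
\]
The \emph{potential} of the state is
\begin{equation}\label{eq:potential}
\Psi=\df(\pi)+\abs T+\lambda\,\E_{b\sim\pi}[k-\gain(b)]+\lambda k\,\frac{\tr e^A}{r}+64d^2\,\E_{b\sim\pi}\err(b).
\end{equation}
If the age is at most $d+1$, then $\gain(b)\le e(S_b,\bigcup_aE_a)\le k$ by~\eqref{eq:hyp}, \eqref{eq:large} and~\eqref{eq:age}. In that case all five terms of~\eqref{eq:potential} are nonnegative.

\begin{lem}\label{lem:step}
Suppose that a state of age $t\le d$ has potential $\Psi\le2\lambda k$ and is not final. Then there is a state of age $t+1$ with potential at most $\Psi-1$.
\end{lem}
\begin{proof}
From $\Psi\le2\lambda k\le d$ we obtain
\begin{equation}\label{eq:invariants}
\abs T\le d,\qquad A\preceq\log(2r)\,I,\qquad\E_{b\sim\pi}\err(b)\le\frac1{64d}.
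\end{equation}
Draw $b_1,\dots,b_q$ independently from $\pi$, and let $S=\bigcup_iS_{b_i}$, so that $m(S)\le qw$. Call the tuple \emph{good} if $f_{b_1},\dots,f_{b_q}$ span a space of dimension at least $2d$ and $\sum_i\err(b_i)\le1$.

As long as the dimension is less than $2d$, each new sample increases it with probability at least $\frac12$, because the state is not final. So the expected number of samples needed to reach dimension $2d$ is at most $4d=q/4$. By~\eqref{eq:invariants}, the expectation of $\sum_i\err(b_i)$ is at most $\frac14$. Two applications of Markov's inequality show that the tuple is good with probability at least $\frac12$.

For each good tuple, fix a $d$-dimensional subspace $U$ of $\operatorname{span}\{f_{b_1},\dots,f_{b_q}\}$ whose elements vanish on $T$. This is possible since $\abs T\le d$.

\begin{claim}\label{claim:escape}
Every $f\in U$ with $\norm f_2=1$ satisfies $\int_\Delta\abs f^2\le\frac12$.
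\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:escape}]
The function $f$ is supported on $S$. For $a\in\Delta$, the identity~\eqref{eq:kernel} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:trunc}
\abs{f(a)-L_af}^2=\Bigl|\int_{S\setminus E_a}K(a,z)f(z)\,dz\Bigr|^2\le\sum_{i=1}^q\rho_a(b_i).
\end{equation}
By~\eqref{eq:hits} and the choice of $U$, we have $f(a)=0$ whenever $\xi_a>0$. Hence
\[
\frac\Lambda2\int_\Delta\abs{L_af}^2da=\langle Af,f\rangle+\sum_{a:\,\xi_a>0}\frac{\xi_a\abs{L_af}^2}{c(a)}\le\log(2r)+\sum_{i=1}^q\err(b_i)\le\frac\Lambda{16}.
\]
Thus $\int_\Delta\abs{L_af}^2da\le\frac18$. By~\eqref{eq:age} and~\eqref{eq:trunc}, we also have
\[
\int_\Delta\abs{f(a)-L_af}^2da\le qt\sigma w\le16w^{-2}\le\frac18.
\]
The claim follows from the triangle inequality.
\end{proof}

We now choose the rows to be marked. For $z\in X$ define the ball
\[
B(z)=\{a\in X:\abs{K(a,z)}\ge\delta\}.
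\]
Then $a\in B(z)$ if and only if $z\in B(a)$, and $m(B(z))\le\delta^{-2}$ by~\eqref{eq:kernel}. For a good tuple, let $F:X\to\C^d$ be the function whose coordinates form an orthonormal basis of $U$, and let $\ell(a)=\abs{F(a)}^2$. Then $\ell$ is supported on $S$, we have $\ell(a)\le K(a,a)\le1$, and $\int_X\ell=d$.

Draw a sequence $Z=(z_1,\dots,z_d)$ of centres, independently given the tuple. Use the distribution $\ell m/d$ if the tuple is good, and the distribution $m/(2r)$ otherwise. Define
\[
\Delta'=\bigcup_{j=1}^dB(z_j)\setminus\Delta,\qquad E'=\Bigl\{z\in X:\int_{\Delta'}\abs{K(a,z)}^2da\ge\sigma\Bigr\}.
\]
These sets depend only on $Z$ and on the old state. They satisfy
\begin{equation}\label{eq:halo}
m(\Delta')\le256w^8,\qquad m(E')\le256w^{15},\qquad e(\Delta',W\setminus E')\le\sigma m(W)
\end{equation}
for every $W\subseteq X$. We mark the rows of $\Delta'$ and set $E_a=E'$ for $a\in\Delta'$. This defines $c(a)$, $\rho_a$, $Q_a$ and $p_a$ for these rows, and by~\eqref{eq:halo} the conditions~\eqref{eq:age} now hold with $t+1$ in place of $t$.

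Let $J$ be uniform on $\{1,\dots,q\}$ and independent of everything else. Put $b=b_J$, which has distribution $\pi$, and let
\[
g=\E\int_{S_b\cap\Delta'}c(a)\,da.
\]

\begin{claim}\label{claim:gain}
We have $g\ge1/512$ and $\Inf(b;Z\mid J)\le\log(2r)$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:gain}]
Fix a good tuple, and put
\[
\eta(a)=\int_S\abs{K(a,z)}^2dz,\qquad\beta(a)=\int_{B(a)}\ell(z)\,dz.
\]
By~\eqref{eq:kernel}, $F(a)=\int_SK(a,z)F(z)\,dz$, so Bessel's inequality gives $\ell(a)\le\eta(a)$. Now split this integral into two parts. The part over $S\cap B(a)$ has squared length at most $\eta(a)\beta(a)$, by the Cauchy--Schwarz inequality. The part over $S\setminus B(a)$ has squared length at most $\delta^2m(S)$, by Bessel's inequality. Together these bounds give
\[
\ell(a)\le2\eta(a)\min\{1,\beta(a)\}+2\delta^2m(S).
\]
Claim~\ref{claim:escape} shows that $\int_{S\setminus\Delta}\ell\ge d/2$. Since $\delta m(S)\le1$, we obtain
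\[
\int_{S\setminus\Delta}\eta(a)\min\{1,\beta(a)\}\,da\ge\frac d4-1.
\]
A row $a\notin\Delta$ lies in $\Delta'$ with probability $1-(1-\beta(a)/d)^d\ge\frac12\min\{1,\beta(a)\}$. Moreover, \eqref{eq:halo} gives
\[
\int_{S\cap\Delta'}(\eta-c)\le e(\Delta',S\setminus E')\le\sigma qw\le\frac12.
\]
Averaging over $Z$, we find that
\[
\E_Z\sum_{i=1}^q\int_{S_{b_i}\cap\Delta'}c\ \ge\ \E_Z\int_{S\cap\Delta'}c\ \ge\ \frac d8-1\ \ge\ \frac d{16}.
\]
The tuple is good with probability at least $\frac12$, so $g\ge d/(32q)=1/512$.

For every tuple, the law of each centre has density at most $2r$ with respect to the probability measure $m/(2r)$. Hence $\Inf(b_1,\dots,b_q;Z)\le d\log(2r)$. As the $b_i$ are independent,
\[
\Inf(b;Z\mid J)=\frac1q\sum_{i=1}^q\Inf(b_i;Z)\le\frac1q\,\Inf(b_1,\dots,b_q;Z)\le\log(2r).\qedhere
\]
\end{proof}

It remains to sample the newly marked rows. Given $Z$, let $\xi=(\xi_a)_{a\in\Delta'}$ be independent Poisson variables with means $p_a$, independent of the tuple and of $J$. Put
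\[
R=\{a\in\Delta':\xi_a>0\},\qquad T'=S_b\cap R.
\]
Let $\pi'$ be the conditional distribution of $b$ given $(J,Z,\xi,T')$. Then $\Delta\cup\Delta'$, $T\cup T'$ and $\pi'$, with the sets $E_a$ and the integers $\xi_a$, form a random state of age $t+1$. We estimate the expected change in each term of~\eqref{eq:potential}, using that $\E\pi'=\pi$.

\textbf{The second and third terms.} We have
\[
\E\abs{T'}\le\E\sum_{a\in S_b\cap\Delta'}p_a=\Lambda g.
\]
So the second term increases by at most $\Lambda g$, while the third decreases by exactly $\lambda g$.

\textbf{The first term.} By~\eqref{eq:large} and~\eqref{eq:halo}, $\E\abs R\le256\Lambda w^8\le w^{10}$. Put $x=w^{-10}$, and compare the conditional law of $T'$ with the distribution that gives a set $W\subseteq R$ probability $x^{\abs W}(1+x)^{-\abs R}$. Gibbs' inequality yields
\[
\Ent(T'\mid J,Z,\xi)\le\log(1/x)\,\E\abs{T'}+x\,\E\abs R\le10\Lambda g\log w+1.
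\]
Since $\xi$ is independent of $(b,J)$ given $Z$, Claim~\ref{claim:gain} now gives
\[
\E\df(\pi')-\df(\pi)\le\Inf(b;Z\mid J)+\Ent(T'\mid J,Z,\xi)\le\log(2r)+10\Lambda g\log w+1.
\]

\textbf{The fourth term.} Condition on $Z$. For $a\in\Delta'$ and $s\in[0,1]$,
\[
\E\,e^{(p_a/2-\xi_a)s}=\exp\bigl(p_a(s/2-1+e^{-s})\bigr)\le1.
\]
Hence $\E\,e^{(p_a/2-\xi_a)Q_a}\preceq I$. Adding the new summands to $A$ one at a time and applying the Golden--Thompson inequality at each step, we see that $\tr e^A$ does not increase in expectation.

\textbf{The fifth term.} By~\eqref{eq:halo}, the expected increase in $\err(b)$ is at most
\[
\Lambda\,\E\int_{\Delta'}\rho_a(b)\,da\le\Lambda\sigma w.
\]
So this term increases by at most $64d^2\Lambda\sigma w=64\Lambda/w^2\le1$.

Summing these estimates and using $g\ge1/512$, the expected change in the potential is at most
\[
\log(2r)+2-g\bigl(\lambda-\Lambda(10\log w+1)\bigr)=\log(2r)+2-512g\,(\log(2r)+3)\le-1.
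\]
Some outcome therefore has potential at most $\Psi-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compress}]
Start from the state of age $0$ in which $\Delta=T=\emptyset$ and $\pi$ is uniform. Its potential is $\lambda k+\lambda k\dim\cV/r\le2\lambda k\le d$. Apply Lemma~\ref{lem:step} for as long as the state is not final. After $d+1$ applications we would have a state of age $d+1$ with negative potential, which is impossible. So we reach a final state of age at most $d$, and this state has $\df(\pi)\le\Psi\le2\lambda k$.

By the definition of a final state and~\eqref{eq:entropy}, the span of fewer than $2d=2w^2$ members of the family contains $f_b$ for at least $\abs Y\exp(-4\lambda k-2\log2)$ indices $b$. This proves the proposition, as $\lambda=O(\log r\log w)$.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}
We have not tried to optimize the exponents $1/20$ and $40$. The following three limitations appear to be more serious.

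\subsection{Larger ranks}
The factor $\log r$ in Proposition~\ref{prop:compress} is paid in two places: when the centre of a ball is named, and when the trace exponential is bounded. It is the reason why Theorem~\ref{thm:rigid} gives nothing new for $r=n^{\Omega(1)}$.

\begin{ques}
For $2\le u\le r^{1/20}$, does Theorem~\ref{thm:zero} hold with exponent $\sqrt u\,(\log u)^{O(1)}$?
\end{ques}

A positive answer would improve~\eqref{eq:classical} whenever $r\ge(\log n)^{40}$ and $r=o(n)$.

\subsection{Denser matrices}
Our proof uses repeatedly that a combination of $16w^2$ columns is still very sparse. This fails when a constant fraction of the entries are nonzero. In that case even the following weak form of Conjecture~\ref{conj:lovett} seems to be open.

\begin{ques}
Does every real $n\times n$ matrix of rank $r$ in which at least half of the entries vanish have an all-zero submatrix of size $e^{-o(r)}n$?
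\end{ques}

\subsection{Other fields}
A finitely generated field of characteristic zero embeds in $\C$, so Theorems~\ref{thm:rigid} and~\ref{thm:zero} hold over every field of characteristic zero. We know of no substitute for Lemma~\ref{lem:scale} in positive characteristic. Over $\mathbb F_2$, the inner product matrix shows that the analogue of Conjecture~\ref{conj:lovett} is false for $u=r/2$, but this example is dense.

\begin{ques}
Does Theorem~\ref{thm:zero} hold over $\mathbb F_2$?
\end{ques}

\appendix
\section{Two known estimates}\label{sec:known}
\begin{proof}[Proof of Proposition~\ref{prop:known}]
(1) Choose $8r$ rows independently and uniformly at random. By Jensen's inequality, the expected fraction of columns that vanish on all of them is at least $(1-u/r)^{8r}\ge e^{-9u}$. While the span of the chosen rows contains fewer than half of all rows, each new choice increases its dimension with probability at least $\frac12$. The dimension never exceeds $r$. So, by Hoeffding's inequality, the final span contains fewer than half of the rows with probability at most $e^{-2r}$. Hence for some choice the span contains at least half of the rows, and a fraction at least $e^{-9u}-e^{-2r}\ge\frac12e^{-9u}$ of the columns vanish on it.

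(2) Let $s=\sqrt u$ and $n=\binom rs$. Index the rows and the columns by the $s$-subsets of $\{1,\dots,r\}$, and put $M_{AB}=\abs{A\cap B}$. This matrix has rank at most $r$, and the fraction of nonzero entries is at most $s^2/r=u/r$. In an all-zero submatrix, the union of the row sets is disjoint from the union of the column sets. One of the two unions has at most $r/2$ elements, so the corresponding side has at most $\binom{\lfloor r/2\rfloor}{s}\le2^{-s}n$ members.
\end{proof}

\end{document}
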